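\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\caE}{\mathcal E}
\newcommand{\caG}{\mathcal G}
\newcommand{\caN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\tmix}{t_{\rm mix}}
\DeclareMathOperator{\erf}{erf}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Mixing times and cutoff for the\\ ``Immediate Exchange Model'' and the KMP model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that on every connected weighted graph with $n$ vertices, the Immediate Exchange Model and the KMP model have total variation mixing time of order $\gamma^{-1}\log n$, where $\gamma$ is the spectral gap of one dual particle. Next we prove cutoff, at an explicit time, whenever the return probability of this particle at time $1/\gamma$ tends to zero. For regular graphs this condition excludes only expanders. Under a logarithmic rate of decay, for instance on tori of every dimension and on hypercubes, we obtain a Gaussian cutoff profile. We also prove worst-case cutoff on the complete graph, which confirms a conjecture of Jain and Mizgerd on Kac's walk. Finally we obtain cutoff for the discrete dual model.
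\end{abstract}

\section{Introduction}
In a kinetic wealth exchange model, pairs of agents meet at random times and redistribute their joint wealth. In the Immediate Exchange Model (IEM) of \cite{HP}, the two agents hand each other independent fractions of what they own. In the KMP model of heat conduction \cite{KMP}, they pool their wealth and split it at random. Van Ginkel, Redig and Sau \cite{GRS} found a discrete dual of the IEM with Beta distributed fractions. They deduced the invariance of products of Gamma distributions and the convergence to equilibrium for two agents, and showed that the expected wealth spreads like a single random walk. One then wants to know how long a large economy takes to reach equilibrium, and whether this random walk already determines the answer.

The spectral gap of these models is now well understood on all graphs \cite{KQS,CQS26}. It does not control the total variation distance, because the law at time $t$ from a deterministic state always has a singular part. For the KMP model, Smith \cite{Sm} obtained mixing bounds on Cayley graphs. Caputo, Labb\'e and Lacoin \cite{CLL} proved cutoff on the segment for shape parameter $\alpha\ge1$, using a monotonicity which is special to one dimension. They left open the case $\alpha<1$ and the size of the window. On the complete graph, cutoff in Wasserstein distance is proved in \cite{CQS25}. For Kac's walk on the sphere, which corresponds to $\alpha=1/2$, Pillai and Smith \cite{PS} found the order of the mixing time. Jain and Mizgerd \cite{JM} proved cutoff from a coordinate vector and conjectured that their upper bound holds from every initial state. For related work on the discrete KMP model see \cite{PR,Tale}. To our knowledge, total variation cutoff was not known for the KMP model on any lattice of dimension at least two, nor for the IEM on any graph. For the exclusion process, cutoff on tori was proved only recently \cite{Ch,HKS}.

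In this paper we treat both models, with arbitrary parameters. Let $p_t$ be the transition kernel of one dual particle and $\gamma$ its spectral gap. We show that the mixing time is of order $\gamma^{-1}\log n$ on every graph (Theorem \ref{order}). If $\max_xp_{1/\gamma}(x,x)\to0$, there is cutoff at the time when $\max_x\|p_t(x,\cdot)-1/n\|_2$ reaches $1/n$. If this return probability is $O(\log^{-2}n)$, the profile is Gaussian (Theorem \ref{cutoff}). For comparison, the condition used for exclusion in \cite{HKS} requires it to be $O(1/n)$. We also prove worst-case cutoff on the complete graph, where it occurs at a strictly later time (Theorem \ref{meanfield}). We do not settle whether cutoff holds on all expanders.

The main new step is a local equilibrium estimate valid from every initial state. Given the time-reversed exchanges, the configuration at time $t$ is the image of an equilibrium configuration under the gradient of an explicit convex function, whose Jacobian we can estimate. Several other ingredients come from earlier work. The time reversal is of the type known for random walks in Dirichlet environment \cite{ST}. The hidden parameter process is from \cite{DFG,GRT}, and was used for mixing in \cite{JM}. Our $\ell^2$ estimates are inspired by those for the averaging process, namely the contraction of \cite{AL} and the renewal equation of \cite{Sau}.

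In Section 2 we define the two-agent models and reverse them in time. In Section 3 we pass to many agents, and in Section 4 we prove local equilibrium. Section 5 gives the order of the mixing time, Section 6 the cutoff and its profile, and Section 7 treats the complete graph. Section 8 deals with the discrete dual.

\section{The model with two agents and its time reversal}
\subsection{Definition of the model}
An exchange between agents $x$ and $y$ replaces the row vector $(\eta_x,\eta_y)$ by $(\eta_x,\eta_y)A$, where
\[
A=\begin{pmatrix}1-U&U\\ W&1-W\end{pmatrix}.
\]
Throughout, we fix one of the following two rules.
\begin{itemize}
\item IEM: $U,W$ are independent $Beta(a,b)$ variables, with $a,b>0$. We put $\alpha=a+b$.
\item KMP: $U$ is $Beta(\alpha,\alpha)$, with $\alpha>0$, and $W=1-U$.
\end{itemize}
In both cases $(U,W)$ is exchangeable. We set $m=\E U$ and $\rho=\E[U(1-U)]/m$. Unless stated otherwise, $c$ and $C$ denote positive constants depending only on the rule.

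\subsection{Time reversal for the two-agent model}
\begin{lemma}\label{two}
Let $G=(G_x,G_y)$ be i.i.d.\ $Gamma(\alpha)$ variables, independent of $A$. Put $G'=GA$ and $\hat A(j,i)=G_iA(i,j)/G'_j$. Then $(G',\hat A)$ has the law of $(G,A)$.
\end{lemma}
\begin{proof}
Let $J(i,j)=G_iA(i,j)$. The pair $(G,A)$ consists of the row sums and the normalized rows of $J$, and $(G',\hat A)$ is the same function of $J^{\top}$. So it suffices that $J$ and $J^\top$ have the same law. For the IEM, the entries of $J$ are independent Gamma variables, with shape $b$ on the diagonal and $a$ off it. For KMP, $J=(G_x+G_y)(B,1-B)^{\top}(W,1-W)$ with $B=G_x/(G_x+G_y)$, and $B,W$ are i.i.d.\ and independent of $G_x+G_y$.
\end{proof}

\section{The model with many agents and its hidden parameters}
\subsection{Definition of the model}
Let $V$ be a set of $n\ge2$ agents, with symmetric rates $c_{xy}\ge0$ defining a connected graph. Each pair $\{x,y\}$ performs independent exchanges at rate $c_{xy}$. We normalize the total wealth to one, so that $\eta_t$ is a probability vector on $V$. Then $\eta_t=\eta_0M_t$, where $M_t=A_1\cdots A_N$ is the product of the exchange matrices up to time $t$, each extended by the identity. Let $\pi$ be the Dirichlet distribution with all parameters $\alpha$, and put
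\[
d(t)=\sup_{\eta}\|\mathrm{Law}(\eta M_t)-\pi\|_{\TV},\qquad \tmix(\eps)=\inf\{t:d(t)\le\eps\}.
\]
A sequence of graphs has \emph{cutoff at} $t_n$ if $\tmix(\eps)/t_n\to1$ for all $\eps\in(0,1)$.

Norms and scalar products on $\R^V$ refer to counting measure, and $\|\cdot\|=\|\cdot\|_2$. Vectors are multiplied and divided coordinatewise. We write $\bar f=n^{-1}\sum_xf_x$ and $Q(f)=\|f-\bar f\|^2$. For $\xi\sim\pi$ we have
\begin{equation}\label{cov}
\E\ip\xi f=\bar f,\qquad \mathrm{Cov}(\ip\xi f,\ip\xi g)=\frac{\ip{f-\bar f}{g-\bar g}}{n(n\alpha+1)}.
\end{equation}
The matrix $P_t=\E M_t$, with entries $p_t(x,y)$, is the semigroup of the random walk with rates $mc_{xy}$. Its Dirichlet form is $\caE(f)=m\sum_{\{x,y\}}c_{xy}(f_x-f_y)^2$, and $\gamma$ denotes its spectral gap.

\subsection{Time reversal}
\begin{proposition}\label{reverse}
Let $\xi^0\sim\pi$ be independent of $M_t$, and let $\xi=\xi^0M_t$. Define $R$ by $\xi^0_xM_t(x,y)=\xi_yR(y,x)$. Then $(\xi,R)$ has the law of $(\xi^0,M_t)$.
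\end{proposition}
\begin{proof}
Condition on the sequence of pairs which meet, and obtain $\xi^0$ by normalizing an i.i.d.\ $Gamma(\alpha)$ vector $G$. By Lemma \ref{two} and induction, $GA_1\cdots A_k,\hat A_1,\dots,\hat A_k$ are independent and distributed as $G,A_1,\dots,A_k$. We have $R=\hat A_N\cdots\hat A_1$, and reversing the sequence of pairs does not change its law.
\end{proof}

In particular $\pi$ is invariant and $d$ is nonincreasing. Let $r_x$ be the column $R\delta_x$, rescaled so that $\bar r_x=1$, and put
\[
u_x=r_x-1,\qquad D=D(t)=\max_x\E\|u_x\|^2 .
\]
Summing the definition of $R$ over $y$ gives $\xi^0_x=\ip\xi{R\delta_x}$. Hence
\begin{equation}\label{rep}
M_t(x,y)=\frac{\xi_y\,r_x(y)}{\ip\xi{r_x}},\qquad\text{with $\xi\sim\pi$ independent of }(r_x)_{x\in V}.
\end{equation}

The \emph{hidden parameter process} $\theta_t\in\R^V$ is the Markov process which jumps from the column vector $\theta$ to $A\theta$ at each exchange. At a fixed time, $\theta_t$, $M_t\theta_0$ and $R\theta_0$ have the same law. For $\theta_0\ge0$, $\theta_0\ne0$, Proposition \ref{reverse} recovers the propagation of mixtures of \cite{DFG,GRT}:
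\begin{equation}\label{mixture}
\eta_0=\frac{\xi^0\theta_0}{\ip{\xi^0}{\theta_0}}\quad\Longrightarrow\quad \eta_t=\frac{\xi\,R\theta_0}{\ip\xi{R\theta_0}}.
\end{equation}

\subsection{Moments of the hidden parameters}
\begin{lemma}\label{L2}
Let $q(t)=\E Q(\theta_t)$ and $C_0=2/(m\rho)$. Then $-q'(t)\ge2\rho\,\E\caE(\theta_t)\ge2\rho\gamma q(t)$. Moreover, for every linear map $B$ into a Euclidean space and $0\le h\le t$,
\begin{equation}\label{ito}
\E\|B(\theta_t-P_{t-h}\theta_h)\|^2\le C_0\int_h^t(-q'(s))\max_z\|BP_{t-s}\delta_z\|^2\,ds.
\end{equation}
\end{lemma}
\begin{proof}
An exchange on $\{x,y\}$ adds $(\theta_x-\theta_y)(W\delta_y-U\delta_x)$ to $\theta$. Hence the drift of $Q(\theta)$ is at most $-2\caE(\theta)+2m^{-1}\E[U^2]\caE(\theta)=-2\rho\caE(\theta)$. Also, $s\mapsto BP_{t-s}\theta_s$ is a martingale, and its bracket grows at rate at most $4m^{-1}\caE(\theta_s)\max_z\|BP_{t-s}\delta_z\|^2$.
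\end{proof}

The vector $u_x$ has the law of $(\theta_t-\bar\theta_t)/\bar\theta_t$ with $\theta_0=\delta_x$. The next lemma deals with the denominator without using negative moments.

\begin{lemma}\label{denom}
For $\theta_0=\delta_x$ and $2\le p\le3$ we have $\E\|u_x\|_p^2\le Cn^2\,\E\|\theta_t-\bar\theta_t\|_p^2$.
\end{lemma}
\begin{proof}
Let $\Delta=(\delta_x-\xi^0)M_t$. By \eqref{rep} and \eqref{cov},
\[
\E[\ip\xi{r_x}\Delta\mid R]=\frac{\alpha\,u_x}{n\alpha+1},\qquad \E[\ip\xi{r_x}^2\mid R]\le1+\frac1\alpha,
\]
where we used $\|u_x\|\le n$. By Cauchy--Schwarz, $\E\|u_x\|_p^2\le Cn^2\E\|\Delta\|_p^2$.

The normalized restriction of $\xi^0$ to $V\setminus\{x\}$ is independent of $\xi^0_x$. Hence so is $\Delta/(1-\xi_x^0)$, and
\[
\E\|\xi^0_x\Delta\|_p^2=\frac{\alpha(\alpha+1)}{(n\alpha+2)(n\alpha+3)}\,\E\|\Delta\|_p^2 .
\]
Finally $\xi^0_x\Delta=\xi f-\ip\xi f\xi$, where $f$ is $R\delta_x$ minus its mean. Given $R$, we have $\E\|\xi f\|_p^2\le Cn^{-2}\|f\|_p^2$. Using $\ip\xi f^2\le\ip\xi{f^2}$ and exchangeability, we also have $\E[\ip\xi f^2\|\xi\|_p^2]\le n^{-1}\|f\|^2\,\E\|\xi\|_p^2\le Cn^{-2}\|f\|_p^2$. These estimates combine to give the claim.
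\end{proof}

\section{Local equilibrium in total variation}
For a positive vector $\theta$, let $\pi_\theta$ be the law of $\xi\theta/\ip\xi\theta$. It is obtained by normalizing independent $Gamma(\alpha)$ variables with scales $\theta_x$. For an initial state $\eta$, put
\[
u_\eta=\sum_x\eta_xu_x,\qquad r_\eta=1+u_\eta,\qquad \caG=\{\|u_\eta\|_\infty\le1/2\}.
\]

\begin{theorem}\label{local}
For every graph, every $\eta$ and every $t\ge0$,
\[
\E\big[1_{\caG}\,\|\mathrm{Law}(\eta M_t\mid R)-\pi_{r_\eta}\|_{\TV}\big]\le CD/\sqrt n .
\]
\end{theorem}
\begin{proof}
Fix $R$ in $\caG$, and regard $M=M_t$ and $\Phi=\eta M$ as functions of $\xi$ through \eqref{rep}. With $s_x=\ip\xi{r_x}$ we have
\[
\Phi=\xi\, r_\eta\,\tau,\qquad \tau_y=\sum_x\frac{\eta_xr_x(y)}{r_\eta(y)}\,\frac1{s_x}.
\]
Dividing by $r_\eta$ and normalizing is a bijection of the simplex. So we must compare the law of $\Psi=\xi\tau/\ip\xi\tau$ with $\pi$.

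\emph{Change of variables.} Identify the open simplex with $\R^V$ modulo constants, through $\xi\propto e^z$. In these coordinates the density of $\pi$ is proportional to $\prod_y\xi_y^\alpha$, and $\Phi$ is the gradient of the convex function
\[
z\mapsto\sum_x\eta_x\log\ip{e^z}{r_x}.
\]
The map $\Psi$ reads $z\mapsto\log\Phi-\log r_\eta$. Its differential is $I-K$, where
\[
K(y,y')=\Phi_y^{-1}\sum_x\eta_xM(x,y)M(x,y').
\]
The matrix $K$ is stochastic, and positive semidefinite in $\ell^2(\Phi)$. Call its eigenvalues $1=k_1\ge k_2\ge\dots\ge k_n\ge0$. The Jacobian of $\Psi$ is $\mathcal J=\prod_{i\ge2}(1-k_i)$, so $0\le\mathcal J\le1$ and $1-\mathcal J\le\chi:=\operatorname{tr}K-1$.

If a convex function has the same gradient at $z$ and $z'$, its Hessian at $z$ annihilates $z'-z$. Hence $\Psi$ is injective on $\{\mathcal J>0\}$, and for every Borel set $B$ a change of variables gives
\[
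\pi(B)\ge\E_\xi\Big[1_{\{\Psi\in B\}}\,\mathcal J\prod_y(\Psi_y/\xi_y)^\alpha\Big].
\]
It follows that
\begin{equation}\label{cv}
\|\mathrm{Law}(\Psi)-\pi\|_{\TV}\le\E_\xi[1\wedge\chi]+\E_\xi\Big[1\wedge\alpha\sum_y\Big|\log\frac{\tau_y}{\ip\xi\tau}\Big|\Big].
\end{equation}

\emph{Estimate of the two terms.} By \eqref{cov} and a union bound, all $s_x$ lie in $[1/2,3/2]$ outside an event of total probability at most $CD/n$. Assume that they do. Then $\tau_y\in[2/3,2]$ and $\Phi_y\ge\xi_y/3$, so
\[
\chi=\sum_{x,y}\eta_x\frac{(M(x,y)-\Phi_y)^2}{\Phi_y}\le3\sum_{x,y}\eta_x\frac{(M(x,y)-\xi_y)^2}{\xi_y}\le12\sum_x\eta_x\ip\xi{u_x^2}.
\]
The right side has mean at most $12D/n$. Next, $\tau$ differs by a constant from the vector
\[
e=r_\eta^{-1}\sum_x\eta_x(u_x-u_\eta)(s_x^{-1}-1).
\]
The sum in \eqref{cv} is therefore at most
\[
\tfrac32\big(\|e\|_1+n\ip\xi{|e|}\big)\le3n\|\xi\|\|e\|\le12n\sum_x\eta_x\|u_x-u_\eta\|\,\|\xi\|\,|\ip\xi{u_x}|.
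\]
By \eqref{cov}, $\E_\xi[\|\xi\|\,|\ip\xi{u_x}|]\le Cn^{-3/2}\|u_x\|$. So the right side has mean at most $CD/\sqrt n$.
\end{proof}

\begin{lemma}\label{gamma}
If $\|v\|_\infty,\|v'\|_\infty\le1/2$, then $\|\pi_{1+v}-\pi_{1+v'}\|_{\TV}\le C\|v-v'\|$. Along a sequence with $\|v\|_\infty\to0$ and $\sqrt\alpha\|v\|\to\sigma<\infty$, we have $\limsup\|\pi_{1+v}-\pi\|_{\TV}\le\erf(\sigma/\sqrt8)$.
\end{lemma}
\begin{proof}
It suffices to compare the products of Gamma distributions. Their relative entropy is at most $C\|v-v'\|^2$, so Pinsker's inequality gives the first claim. For $v'=0$ their distance is $\E(1-e^{-Z})_+$, where $Z=\sum_y(v_yG_y-\alpha\log(1+v_y))$ and the $G_y$ are i.i.d.\ $Gamma(\alpha)$. By Lindeberg's theorem $Z$ converges in law to $N(\sigma^2/2,\sigma^2)$, which gives the second claim.
\end{proof}

Since $\Pb(\caG^c)\le4D$, $\E\|u_\eta\|\le\sqrt D$ and $d\le1$, we conclude that on every graph
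\begin{equation}\label{dD}
d(t)\le C\sqrt{D(t)},\qquad D(t)\le Cn^2\max_xq_x(t).
\end{equation}
Here $q_x$ is the function $q$ of Lemma \ref{L2} for $\theta_0=\delta_x$.

\section{The mixing time on an arbitrary graph}
\begin{theorem}\label{order}
On every connected weighted graph with $n$ vertices,
\[
d(t)\le Cne^{-\rho\gamma t}\quad\text{for all }t,\qquad d(t)\ge1-Cn^{-c}\quad\text{for }t\le c\,\gamma^{-1}\log n .
\]
\end{theorem}

In the proofs of this section and the next we rescale time so that $\gamma=1$. Second moments do not give the lower bound when the slowest eigenfunction is localized. For that case we show that wealth cannot leave a slow set too quickly.

\begin{lemma}\label{trap}
There is $\kappa>0$ with the following property. Let $f\ge0$ be nonzero, with support $S$ and $\caE(f)\le L\|f\|^2$. Then there is $g\ge0$, supported in $S$ and with $\max g=1$, such that $Y_t=\ip{\eta_t}g$ satisfies
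\[
\Pb\Big(\inf_{s\le t}Y_s\le Y_0e^{-C_1t-v}\Big)\le e^{-\kappa v},\qquad t,v\ge0,
\]
for every initial state with $Y_0>0$. The constant $C_1$ depends only on $L$ and the rule.
\end{lemma}
\begin{proof}
For small $\kappa$, the function $F(z)=\E(1-U+Uz)^{-\kappa}-1$ is bounded, continuous and decreasing on $[0,\infty)$. Put $l(z)=1\wedge|\log z|$. Clearly $|F|\le Cl$. We claim that, for $\kappa$ small enough,
\[
F(z)+F(1/z)\le-c\,l(z)^2 .
\]
Let $X_w=\log(1-U+Ue^w)$, and fix $w_0>0$ with $\E X_{w_0}+\E\log(1-U)>0$. For $|w|\ge w_0$ we have $F(e^w)+F(e^{-w})\le F(e^{w_0})+F(0)$, which is negative for small $\kappa$. For $|w|\le w_0$, Taylor's formula and the bounds $|X_w|\le|w|$, $X_w\ge\log(1-U)$ give
\[
F(e^w)+F(e^{-w})\le-\kappa\,\E\log\big(1+2U(1-U)(\cosh w-1)\big)+C\kappa^2w^2.
\]
This proves the claim. Splitting $F(z)$ and $F(1/z)$ into their half sum and half difference, we get for $A,B\ge0$ and $z>0$
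\begin{equation}\label{pair}
A^2F(z)+B^2F(1/z)\le-c(A+B)^2l(z)^2+C|A-B|(A+B)\,l(z)\le C(A-B)^2 .
\end{equation}

For $g\ge0$ supported in $S$, put $(\caN g)_x=g_x\sum_yc_{xy}F(g_y/g_x)$, with value $0$ if $g_x=0$. This map is continuous, and $Kg-\caN g\ge0$ for a large $K$ independent of $g$. Apply Brouwer's theorem to the normalization of $g\mapsto Kg-\caN g+\eps1_S$. We obtain a probability vector $g$, positive on $S$, with $\caN g=\lambda g+\eps1_S$ for some $\lambda$ which stays bounded as $\eps\to0$. Multiply by $f_x^2/g_x$ and sum over $S$. By \eqref{pair}, and since an edge leaving $S$ contributes $c_{xy}f_x^2F(0)$, we get $\lambda\|f\|^2\le C\caE(f)$. A subsequential limit as $\eps\to0$, rescaled, gives $g$ with $\max g=1$ and $\caN g\le CL\,g$.

An exchange $A$ multiplies $Y$ by at least $\sum_{x:g_x>0}(\eta_xg_x/Y)\,(Ag)_x/g_x$. By Jensen's inequality, the drift of $Y^{-\kappa}$ is at most $Y^{-\kappa-1}\ip\eta{\caN g}\le CL\,Y^{-\kappa}$. So $e^{-CLt}Y_t^{-\kappa}$ is a supermartingale, and the maximal inequality concludes the proof.
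\end{proof}

\begin{proof}[Proof of Theorem \ref{order}]
The upper bound follows from \eqref{dD} and Lemma \ref{L2}. For the lower bound, let $f$ be a unit eigenfunction for the gap, and put $f'=(|f|-n^{-1/4})_+$. Then $\caE(f')\le1$, and the support of $f'$ has at most $\sqrt n$ points.

Suppose that $\|f'\|\ge1/2$. Apply Lemma \ref{trap} to $f'$ and start with all the wealth at a maximum of $g$. For $t\le(\log n)/(8C_1)$ we have $Y_t\ge n^{-1/4}$ with probability at least $1-n^{-\kappa/8}$. Under $\pi$ the mean of $Y$ is at most $n^{-1/2}$, and the bound follows.

Otherwise, let $\tilde f$ be $f$ truncated to $[-n^{-1/4},n^{-1/4}]$, so that $\ip{\tilde f}f\ge1/2$. Let $v$ be $n^{1/4}\tilde f/2$ minus its mean. Then $\|v\|_\infty\le1$, $\|v\|^2\le\sqrt n$ and $\ip vf\ge n^{1/4}/4$. Use \eqref{mixture} with $\theta_0=1+v$, and note that $0\le\theta_t\le2$. For $t\le(\log n)/8$, the variable $n\ip\xi{\theta_tv}$ has mean $\ip{P_tv}v\ge n^{3/8}/16$. By \eqref{cov} and \eqref{ito}, its variance is at most $C\sqrt n$. So $n\ip{\eta_t}v\ge n^{3/8}/64$ with probability $1-O(n^{-1/4})$. By \eqref{cov}, this event has probability $O(n^{-1/4})$ under $\pi$.
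\end{proof}

\section{Cutoff and the Gaussian profile}
Define
\[
\varphi(t)=\max_x\|p_t(x,\cdot)-1/n\|^2=\max_xp_{2t}(x,x)-\frac1n,\qquad \omega=\max_xp_{1/\gamma}(x,x),
\]
and let $t_*$ solve $\varphi(t_*)=n^{-2}$. Since $e^{-2\gamma t}/n\le\varphi(t)\le e^{-2\gamma t}$, we have $\frac12\log n\le\gamma t_*\le\log n$.

\begin{theorem}\label{cutoff}
Consider a sequence of connected weighted graphs with $n\to\infty$.
\begin{itemize}
\item[a)] If $\omega\to0$, there is cutoff at $t_*$.
\item[b)] If $\omega=O(\log^{-2}n)$, then
\begin{equation}\label{profile}
\sup_{t\ge0}\Big|d(t)-\erf\Big(n\sqrt{\alpha\varphi(t)/8}\Big)\Big|\longrightarrow0 .
\end{equation}
In particular $\tmix(\eps)=t_*+O(1/\gamma)$ for each $\eps\in(0,1)$.
\end{itemize}
\end{theorem}

For the proof we assume $\gamma=1$ and $\omega\to0$, and constants may depend on the sequence. The function $\varphi$ is a maximum of positive combinations of exponentials, so it is log-convex. We have
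\begin{equation}\label{convex}
\varphi(t+s)\le e^{-2s}\varphi(t),\qquad \varphi(s)\le\varphi(t)^{s/t}\quad\text{for }s\le t .
\end{equation}
Since $\varphi(1/2)\le\omega$, it follows that $\varphi(s)\to0$ for each fixed $s>0$. We put $\beta=2(\log n)/t_*\in[2,4]$.

\subsection{Concentration of the hidden parameters}
A \emph{weight} is a function $w(s)=e^{-\Gamma s}(1+s)^{-2}$, where $\Gamma\in[0,8]$ may depend on $n$.

\begin{lemma}\label{renewal}
Suppose that $T\to\infty$ and $\varphi\le Cw$ on $[0,T]$ for a weight $w$. Then, uniformly in $x$ and with $\theta_0=\delta_x$:
\begin{itemize}
\item[a)] $q\le C'w$ on $[0,T]$ for large $n$;
\item[b)] there is $h_n\to0$ with $q(h_n)\to0$ and $\E Q(\theta_T-P_{T-h_n}\theta_{h_n})=o(w(T))$.
\end{itemize}
\end{lemma}
\begin{proof}
Put $\nu=C_0/(1+C_0)<1$. For $h\in(0,1]$ let
\[
I(h',t)=\int_{h'}^{t-h}(-q'(s))\varphi(t-s)\,ds .
\]
By orthogonality of martingale increments, \eqref{ito} and $\varphi\le1$, we have $q(t)\le\varphi(t)+C_0(q(t-h)-q(t))+C_0I(0,t)$. Hence
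\begin{equation}\label{rec}
q(t)\le\varphi(t)+\nu q(t-h)+I(0,t),\qquad t\ge h.
\end{equation}
Let $K=\max_{[0,T]}q/w$. Take an integer $L\ge1$, $h'\le1$ and $2L\le t\le T$. Cut the integral at $L$ and $t-L$, and cover the middle part by unit intervals. This gives
\begin{equation}\label{I}
\begin{split}
I(h',t)&\le q(h')\varphi(t-L)+q(t-L)\varphi(h)+\sum_{L\le j\le t-L}q(j)\varphi(t-j-1)\\
&\le w(t)\big[C_L\,q(h')+C_LK\varphi(h)+CK/L\big],
\end{split}
\end{equation}
because $w(j)w(t-j)/w(t)\le2(1+j)^{-2}+2(1+t-j)^{-2}$.

a) Fix $h$ with $\nu':=\nu e^{10h}<1$, so that $\nu w(t-h)\le\nu'w(t)$. Choose $L$ large, and then $n$ large. By \eqref{rec} and \eqref{I}, $q(t)/w(t)\le C_L+K(1+\nu')/2$ for $2L\le t\le T$. For $t\le2L$ we have $q/w\le C_L$. So $K$ is bounded.

b) Iterate \eqref{rec} with $h=s/k$, using $I(0,t)\le\varphi(h)$. We get $q(s)\le\nu^k+2\varphi(s/k)/(1-\nu)$. Thus $q(s)\to0$ for each fixed $s>0$, and we can choose $h_n\to0$ with $\max_xq_x(h_n)\to0$.

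For $t\ge h_n$ write $q(t)=q^0(t)+z(t)$, where $q^0(t)=\E Q(P_{t-h_n}\theta_{h_n})$ and $z(t)=\E Q(\theta_t-P_{t-h_n}\theta_{h_n})$. Fix $h=1/k$ and let $t\in[T-1,T]$. Since $q^0$ is convex, $q^0(t-h)-q^0(t)\le hq(t-1)\le Chw(T)$. Since $L$ is arbitrary in \eqref{I}, $I(h_n,t)=o(w(T))$. By \eqref{ito}, $z(t)\le C_0(q(t-h)-q(t))+C_0I(h_n,t)$, and therefore
\[
z(t)\le\nu z(t-h)+(Ch+o(1))w(T).
\]
After $k$ iterations, $z(T)\le C(\nu^k+1/k+o(1))w(T)$. As $k$ is arbitrary, b) follows.
\end{proof}

We call a sequence $T\to\infty$ \emph{regular} if, for some weight, $\varphi\le Cw$ on $[0,T]$ and $w(T)\le C\varphi(T)$. In that case $\varphi(T)\ge e^{-CT}$, and \eqref{convex} gives $\varphi(T+s)=e^{O(|s|)}\varphi(T)$ for bounded $s$. In particular $T+O(1)$ is again regular. We write $o_P$ for little $o$ in probability.

\begin{proposition}\label{selfav}
Let $T$ be regular, and put $\varphi=\varphi(T)$ and $f_x=p_T(x,\cdot)-1/n$. At time $T$ we have $D\le Cn^2\varphi$ and, uniformly in $x$,
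\[
\|u_x\|\le(1+o_P(1))\,n\sqrt\varphi,\qquad\|u_x\|_\infty=o_P(n\sqrt\varphi),\qquad\|f_x\|_\infty=o(\sqrt\varphi).
\]
If $\|f_x\|^2=\varphi$, then $\|u_x-nf_x\|=o_P(n\sqrt\varphi)$.
\end{proposition}
\begin{proof}
The bound on $D$ follows from \eqref{dD} and Lemma \ref{renewal}. Let $\theta_0=\delta_x$, $h=h_n$ and $\mu_t=n\bar\theta_t$. Then $\E\mu_h=1$, and \eqref{ito} gives $\E(\mu_T-\mu_h)^2\le C_0q(h)\to0$. The variable $n\ip\xi{\theta_T}$ has conditional mean $\mu_T$ given $\theta_T$, and has the law of $n\xi^0_x$. So $\Pb(\mu_T\le\eps)\le\Pb(n\xi^0_x\le\sqrt\eps)+\sqrt\eps$, and
\begin{equation}\label{tight}
1/\mu_T\ \text{ is tight.}
\end{equation}
By Lemma \ref{renewal}, $u_x=n(\theta_T-\bar\theta_T)/\mu_T$ is within distance $o_P(n\sqrt\varphi)$ of $nZ/\mu_T$, where
\[
Z=\sum_z\theta_h(z)\big(p_{T-h}(z,\cdot)-1/n\big).
\]
We have $\|Z\|\le\mu_h\sqrt{\varphi(T-h)}$, $\varphi(T-h)\sim\varphi$, and $\mu_h/\mu_T\to1$ in probability. By Cauchy--Schwarz, $|p_t(z,y)-1/n|^2\le\varphi(1)\varphi(t-1)$, which is $o(\varphi)$ for $t\in[T-1,T]$. This proves the displayed bounds.

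Suppose $\|f_x\|^2=\varphi$. Since $\E Z=f_x$, the nonnegative variable $\mu_h\sqrt{\varphi(T-h)\varphi}-\ip Z{f_x}$ has mean $o(\varphi)$. Expanding the square gives $\|Z-\mu_hf_x\|^2=o_P(\varphi)$.
\end{proof}

\subsection{The profile}
\begin{proposition}\label{regprofile}
If $t_*$ is regular, then \eqref{profile} holds.
\end{proposition}
\begin{proof}
By monotonicity and \eqref{convex}, it suffices to treat times $T=t_*+O(1)$ along which $n\sqrt{\alpha\varphi(T)}\to\sigma\in(0,\infty)$. Then $D$ is bounded, so the variables $\|u_x\|$ are uniformly integrable. Proposition \ref{selfav} gives $\max_x\E(\sqrt\alpha\|u_x\|-\sigma)_+\to0$ and $\max_x\E\|u_x\|_\infty\to0$. By convexity the same holds for $u_\eta$, uniformly in $\eta$. Theorem \ref{local} and Lemma \ref{gamma} now give $\limsup d(T)\le\erf(\sigma/\sqrt8)$.

Conversely, start from $\delta_x$ with $\|f_x\|^2=\varphi(T)$. Put $e=f_x/\|f_x\|$ and $X(\eta)=\sqrt\alpha\,n\ip\eta e$. Since $\bar e=0$ and $\|e\|_\infty\to0$, Lindeberg's theorem shows that $X(\xi)$ converges in law to $N(0,1)$. By \eqref{rep},
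\[
X(\eta_T)=\frac{X(\xi)+\sqrt\alpha\,n\ip\xi{u_xe}}{1+\ip\xi{u_x}} .
\]
The denominator tends to one in probability. Given $R$, the second term of the numerator has mean $\sqrt\alpha\ip{u_x}e=\sigma+o_P(1)$ and variance at most $\|u_xe\|^2=o_P(1)$. So $X(\eta_T)$ converges in law to $N(\sigma,1)$, and the event $\{X>\sigma/2\}$ gives the matching lower bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cutoff} b)]
Let $\ell(s)=-\log\varphi(s)-\beta s$. This function is concave and nonnegative on $[0,t_*]$, and $\ell(t_*)=0$. Using the weight with $\Gamma=\beta-2t_*^{-1}\log(1+t_*)$, we see that $t_*$ is regular as soon as
\begin{equation}\label{crit}
\ell(s)\ge2(1-s/t_*)\log(1+s)-C,\qquad0\le s\le t_* .
\end{equation}
If $\omega=O(\log^{-2}n)$, then $\ell(1/2)\ge2\log(1+t_*)-C$. By concavity, $\ell(s)\ge(1-s/t_*)\ell(1/2)$ for $s\ge1/2$. So \eqref{crit} holds.
\end{proof}

\subsection{Cutoff without a rate}
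\begin{proof}[Proof of Theorem \ref{cutoff} a)]
Fix $\eps\in(0,1/4)$; constants may depend on $\eps$. Since $\varphi(s)\le e^{-\beta s}$ on $[0,t_*]$, Lemma \ref{renewal} applies with $\Gamma=(1-\eps)\beta$. Together with Lemma \ref{L2} and \eqref{dD}, it gives
\begin{equation}\label{upper}
D(t_*+s)\le Cn^{2\eps}e^{-2\rho s}.
\end{equation}
As $\eps$ is arbitrary, this proves the upper bound on the mixing time.

For the lower bound we may assume that $\ell(t_*/2)/t_*$ converges. If the limit is positive, concavity gives $\ell(s)\ge c\,s(1-s/t_*)$. Then \eqref{crit} holds and Proposition \ref{regprofile} applies. We therefore assume that the limit is zero. By concavity, $\max_{[0,t_*]}\ell\le2\ell(t_*/2)=o(t_*)$. We shall find a small set which keeps too much wealth until time $(1-4\eps)t_*$.

Take the weight with $\Gamma=(1+\eps)\beta$. For large $n$ we have $\varphi(1)<w(1)$ and $\varphi(t_*)>w(t_*)$. Let $T$ be the first time after $1$ at which $\varphi=w$. Then $T\to\infty$, since $w(T)\le\varphi(1)\to0$, and $T$ is regular. Also $\eps\beta T\le\ell(T)$, so $T=o(t_*)$. Put $\varphi=\varphi(T)$ and $\zeta=\varphi/T$. For large $n$,
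\[
\zeta\ge e^{-(1+2\eps)\beta T}=n^{-o(1)}.
\]
Fix $x$ with $\|f_x\|^2=\varphi$, and let $\theta_0=\delta_x$.

\medskip\noindent\emph{Step 1: $\Pb(M_{2T}(x,x)\ge\zeta)\to1$.}
Write $M_{2T}=M_TM_T'$ with independent factors, and $M_T'\delta_x=\mu'r'/n$ with $\bar r'=1$. By \eqref{rep},
\[
M_{2T}(x,x)=\frac{\mu'}{\ip\xi{r_x}}\cdot\frac{\ip{r_x}{r'}}{n^2}\cdot\frac{n\ip\xi{r_xr'}}{\ip{r_x}{r'}} .
\]
The inverse of the first factor is tight, by \eqref{tight} and $\E\ip\xi{r_x}=1$. The second factor is at least $(1-o_P(1))\varphi$, by Proposition \ref{selfav}. The third is an average of the variables $n\xi_y$, with weights independent of $\xi$. Its inverse is tight by Jensen's inequality, since $\E|\log n\xi_y|\le C$. So $\varphi/M_{2T}(x,x)$ is tight.

\medskip\noindent\emph{Step 2: a slow set which communicates with $x$.}
By Lemmas \ref{L2} and \ref{renewal}, there is $T'\in[T-1,T]$ such that $\theta=\theta_{T'}$ satisfies $\E\caE(\theta)\le C\varphi$. Moreover $\E\|\theta\|^2=q(T')+\E\mu_{T'}^2/n\le C\varphi$. The probability vector $\mathbf p=\E\theta$ satisfies $\|\mathbf p\|^2\ge\varphi$ and $\caE(\mathbf p)\le C\varphi$.

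Let $\psi=\E[\theta\wedge K\mathbf p]$. Since $(\theta-K\mathbf p)_+\le\theta^2/(4K\mathbf p)$, a large constant $K$ gives $\ip\psi{\mathbf p}\ge\frac34\|\mathbf p\|^2$. Put
\[
f=\big(\psi-\mathbf p/4-\|\mathbf p\|^2/4\big)_+ .
\]
Then $\ip f{\mathbf p}\ge\|\mathbf p\|^2/4$, so $\|f\|^2\ge\varphi/16$. By convexity and the contraction properties of $\caE$, we have $\caE(f)\le C\varphi$. Thus Lemma \ref{trap} applies with bounded $L$. Let $S,g,Y$ be as in that lemma, and let $g(y_0)=1$.

For $y\in S$ we have $\mathbf p_y\ge\psi_y\ge\varphi/4$, so $|S|\le4/\varphi\le1/\zeta$. We also have $\psi_y\ge\mathbf p_y/4$, so $\Pb(\theta_y\ge\mathbf p_y/8)\ge1/(8K)$. Now $M_{T'}(y,x)$ and $R(y,x)$ have the law of $\theta_y$. Furthermore $M_{T'}(x,y)=R(y,x)\xi_y/\xi^0_x$, and $\xi_x^0/\xi_y$ is tight. Hence, with $c_0=1/(16K)$ and $n$ large,
\begin{equation}\label{comm}
\Pb(M_{T'}(y,x)\ge\zeta)\ge c_0,\qquad\Pb(M_{T'}(x,y)\ge\zeta)\ge c_0\qquad(y\in S).
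\end{equation}

\medskip\noindent\emph{Step 3: one long period.}
Fix an integer $J\ge2$ and put $\tau=2J^2T$. Constants below do not depend on $J$. Write $M_{s,t}$ for the product of the exchanges during $(s,t]$, and let $H=(2C_1+1)JT$. Start from any state with $Y_0>0$, and consider the following events.
\begin{enumerate}
\item $Y_s\ge e^{-H}Y_0$ for all $s\le2JT$.
\item For some $1\le j\le J$, the richest vertex $y$ of $S$ at time $2jT-T'$ satisfies $M_{2jT-T',2jT}(y,x)\ge\zeta$.
\item $M_{2(j-1)T,2jT}(x,x)\ge\zeta$ for all $1\le j\le J^2$.
\item $M_{2jT,2jT+T'}(x,y_0)\ge\zeta$ for some $J^2-J\le j<J^2$.
\item $Y_\tau\ge e^{-H}Y_{2jT+T'}$ for all $J^2-J\le j<J^2$.
\end{enumerate}
Events 1, 3 and 5 have probability $1-o(1)$, by Lemma \ref{trap} and Step 1. By \eqref{comm} and the Markov property, events 2 and 4 each fail with probability at most $(1-c_0)^J$. The richest vertex of $S$ owns at least $Y/|S|\ge\zeta Y$. Following this wealth to $x$ and then to $y_0$, we find that on all five events
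\[
Y_\tau\ge e^{-2H}\zeta^{J^2+3}Y_0 .
\]
So the rate of loss $\mathcal X=\tau^{-1}\log(Y_0/Y_\tau)$ is then at most $(1+2\eps)\beta/2+C/J$. Without any conditioning, Lemma \ref{trap} gives $\E(\mathcal X-C_1)_+\le1/(\kappa\tau)$. Therefore, uniformly in the initial state,
\[
\E\big(\mathcal X-(1+2\eps)\beta/2\big)_+\le C/J+o(1).
\]

\medskip\noindent\emph{Step 4: conclusion.}
Start from $\delta_{y_0}$. Let $t$ be the first multiple of $\tau$ after $(1-4\eps)t_*$, and recall that $\tau=o(t_*)$. Sum the last bound over the periods and use Markov's inequality. With probability at least $1-C/J-o(1)$,
\[
Y_t\ge e^{-(1+3\eps)\beta t/2}\ge n^{-1+\eps}.
\]
Under $\pi$ the mean of $Y$ is at most $|S|/n=n^{-1+o(1)}$. Since $J$ is arbitrary, $d((1-4\eps)t_*)\to1$.
\end{proof}

\subsection{Examples}
\begin{corollary}
Consider connected simple graphs with unit rates and $n\to\infty$. Let $\lambda=\gamma/m$ be the gap of the Laplacian and $d_{\min}$ the minimal degree. If $\lambda=o(d_{\min})$, there is cutoff at $t_*$. If $\lambda=O(d_{\min}\log^{-6}n)$, then \eqref{profile} holds.
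\end{corollary}
\begin{proof}
It suffices to show that $\omega>2/n$ implies $\omega^3\le32\lambda/d_{\min}$. Let $g=p_{1/\gamma}(x,\cdot)$ with $g_x=\omega$. The spectral decomposition gives $\caE(g)/m\le\lambda\omega$. The set $B=\{g\ge\omega/2\}$ has at most $2/\omega<n$ points. If $d_{\min}\ge4/\omega$, at least half of the neighbors of $x$ lie outside $B$, so $\lambda\omega\ge d_{\min}\omega^2/8$. Otherwise, a shortest path from $x$ to $B^c$ gives $\lambda\omega\ge\omega^3/8\ge d_{\min}\omega^4/32$.
\end{proof}

On the torus $(\mathbb Z/N\mathbb Z)^k$ with $k$ fixed, we have $n=N^k$ and $\gamma=2m(1-\cos(2\pi/N))$. Fourier expansion of $\varphi$ in \eqref{profile} gives
\[
d\Big(\frac{\frac12\log n+s}\gamma\Big)\longrightarrow\erf\Big(\frac{\sqrt{\alpha k}}2\,e^{-s}\Big),\qquad s\in\R .
\]
The same formula holds on the segment, with $k=1$ and $\gamma=2m(1-\cos(\pi/N))$. For total variation, this answers the two questions from \cite{CLL} mentioned in the introduction. On the hypercube $\{0,1\}^k$ with $k\to\infty$, we have $\gamma=2m$, and the distance at time $(\frac12\log(kn)+s)/\gamma$ tends to $\erf(\sqrt{\alpha/8}\,e^{-s})$.

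\section{Cutoff on the complete graph}
Now let $c_{xy}=1/n$ for all $x\ne y$, so that $\gamma=m$. Put
\[
\Lambda(p)=1-\E[U^p+(1-U)^p],\qquad\lambda_*=\sup_{p>0}\Lambda(p)/p .
\]

\begin{theorem}\label{meanfield}
On the complete graph there is cutoff at $\lambda_*^{-1}\log n$.
\end{theorem}

For the original model of \cite{HP}, this time is $(3+2\sqrt2)\log n$, whereas $t_*\sim2\log n$. So the hypothesis of Theorem \ref{cutoff} a) cannot simply be dropped. The branching lower bound, the $\ell^p$ drift and the second moment of the mixture in the proof below follow the strategy of \cite{JM}. What is new is the passage to an arbitrary initial state.

\begin{proof}
\emph{Lower bound.} Let $Z_T=\max_yM_T(x,y)$. Following the larger fraction at each exchange shows that $-\log_2Z_T$ is stochastically dominated by a Poisson variable of mean $T$. Consider the fragmentation of a unit mass in which each piece splits at rate one in proportions $U,1-U$, and let $e^{-B_T}$ be its largest piece. For fixed $T$, $Z_T$ converges in law to $e^{-B_T}$ as $n\to\infty$. The speed theorem for branching random walks \cite[Corollary 2]{Bi} states that $B_T/T\to\lambda_*$ almost surely. By the domination, we can fix $T$ such that $\E[-\log Z_T]\le(1+\eps)\lambda_*T$ for large $n$, with bounded variance.

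Starting from $\delta_x$, the largest wealth at time $kT$ dominates a product of $k$ independent copies of $Z_T$. Take $k=\lceil(1-2\eps)(\log n)/(\lambda_*T)\rceil$. By Chebyshev's inequality, this wealth exceeds $n^{-1+\eps}$ with probability tending to one. Under $\pi$ it is $O((\log n)/n)$ with probability tending to one.

\medskip\noindent\emph{An $\ell^p$ estimate.} The function $\Lambda$ is strictly concave, and $\Lambda(2)/2=\Lambda(3)/3=\rho m$. Hence $\lambda_*=\Lambda(p)/p$ for some $p\in(2,3)$, and $2\lambda_*>\Lambda(2)$. The inequality $-u\log u\le(1-u^2)/2$ on $(0,1]$ gives $\Lambda'(2)\le\frac34\Lambda(2)$. Thus $\Lambda(p)/\Lambda(2)\le(3p-2)/4\le p^2/(p+2)$, that is,
\begin{equation}\label{exponent}
\Lambda(2)/\lambda_*\ge1+2/p .
\end{equation}

We bound the drift of $N(\theta)=\|\theta-\bar\theta\|_p^2$, and may assume $\bar\theta=0$. From $|s+s'|^p\le|s|^p+|s'|^p+C(|s|^{p-1}|s'|+|s||s'|^{p-1})$ and H\"older's inequality, the drift of $\|\theta\|_p^p$ is at most
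\[
-(1-1/n)\Lambda(p)\|\theta\|_p^p+Cn^{1/p-1}\|\theta\|_p^{p-1}\|\theta\|_1 .
\]
Recentering after an exchange on $\{x,y\}$ changes the $\ell^p$ norm by at most $n^{1/p-1}|\theta_x-\theta_y|$. By concavity of $s\mapsto s^{2/p}$, the drift of $N$ is therefore at most
\[
-2(1-1/n)\lambda_*N+Cn^{1/p-1}\|\theta\|_1\sqrt N\le-(2\lambda_*-\eps')N+C_{\eps'}n^{2/p-1}Q(\theta),
\]
for any $\eps'>0$ and large $n$. Lemma \ref{L2} gives $q_x(t)\le e^{-\Lambda(2)t}$. Let $t=(1+\eps)\lambda_*^{-1}\log n$, with $\eps'$ small compared with $\eps$. By \eqref{exponent},
\[
\E N(\theta_t)\le e^{-(2\lambda_*-\eps')t}+C_{\eps'}\,t\,n^{2/p-1}e^{-\Lambda(2)t}=o(n^{-2}).
\]
Lemma \ref{denom} now gives $\E\|u_x\|_3^2\to0$. By H\"older's inequality, $D=o(n^{1/3})$.

\medskip\noindent\emph{Upper bound.} Let $\eta$ be arbitrary. Round its coordinates down to the grid $\{0\}\cup\{n^{-2}(1+n^{-1/4})^j:j\ge0\}$, and call the result $\eta'$. Then $\|\eta-\eta'\|_1\le2n^{-1/4}$, and $\eta'$ has $K=O(n^{1/4}\log n)$ level sets. Put $v=\sum_x\eta'_xu_x$. We have $\E\|v\|_3\to0$ and $\E\|v-u_\eta\|\le2n^{-1/4}\sqrt D\to0$. The law of $v$ is invariant under permutations within the level sets.

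Let $\Pi$ be the orthogonal projection onto vectors which are constant on each level set. The vector $u_x$ has sum zero and is exchangeable outside $x$. Its component in $\{f:f_x=0,\ \bar f=0\}$ therefore has an isotropic second moment, and the remaining component has norm at most $2|u_x(x)|$. So
\[
\E\|\Pi u_x\|\le\sqrt{KD/(n-2)}+2\E|u_x(x)|\to0 .
\]
Hence $\|\Pi v\|+\|v\|_3\le\eps_n$ with probability $1-o(1)$, for some $\eps_n\to0$ independent of $\eta$. Condition $v$ on this event, which preserves the permutation invariance. By Theorem \ref{local} and Lemma \ref{gamma}, the law of $\eta M_t$ is within $o(1)$ of the mixture $\E\pi_{1+v}$.

Let $v'$ be an independent copy of $v$. Integrating the Gamma densities gives
\[
1+4\|\E\pi_{1+v}-\pi\|^2_{\TV}\le1+\chi^2(\E\pi_{1+v}\,|\,\pi)\le\E\prod_y(1-v_yv'_y)^{-\alpha}.
\]
The permanent inequality of \cite{CaLL} states that, for a nonnegative $k\times k$ matrix $(b_{ij})$ and a uniform permutation $\sigma$,
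\[
\E\prod_ib_{i\sigma(i)}\le\prod_i\Big(\frac1k\sum_jb_{ij}^2\Big)^{1/2}.
\]
Apply it in each level set, and use $(1-s)^{-2\alpha}\le1+2\alpha s+Cs^2$ for $|s|\le1/2$. We obtain
\[
\E\prod_y(1-v_yv'_y)^{-\alpha}\le\E\exp\big(\alpha\ip{\Pi v}{\Pi v'}+C\|v\|_4^2\|v'\|_4^2\big)\to1 .
\]
All bounds are uniform in $\eta$, so $d(t)\to0$.
\end{proof}

\begin{remark}[Kac's walk]
In Kac's walk on the sphere, a pair of coordinates is rotated by a uniform angle. The squared coordinates follow the KMP model with $\alpha=1/2$. On the event that some coordinate was never updated, their law is singular with respect to $\pi$. On the complement, the signs of the nonzero coordinates are independent and uniform given the squares. So the two total variation distances coincide, and Theorems \ref{order}, \ref{cutoff} and \ref{meanfield} apply to Kac's walk.

The upper bound above uses only one-step drift inequalities and identities which hold given the number of exchanges. It therefore holds in discrete time too, with $nt/2$ steps in place of time $t$. Hence Kac's walk mixes from every initial state in $(1+o(1))\,n\log n/(2\lambda_*)$ steps, as conjectured in \cite{JM}.
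\end{remark}

\section{Cutoff for the discrete dual process}
In the discrete model there are $k$ coins. At an exchange on $\{x,y\}$, given $(U,W)$, each coin at $x$ moves with probability $U$ and each coin at $y$ with probability $W$, independently. For the IEM this is the Beta binomial dual of \cite{GRS}. Given $M_t$, the coins are independent, and a coin started at $x$ has law $M_t(x,\cdot)$. In equilibrium they are i.i.d.\ with law $\xi$, given $\xi\sim\pi$.

\begin{theorem}
If $\omega\to0$ and $k/n$ stays bounded away from $0$ and $\infty$, the discrete model has cutoff at $t_*$.
\end{theorem}
\begin{proof}
By \eqref{rep}, $\sqrt{M_t(x,\cdot)/\xi}$ is the normalization of $\sqrt{r_x}$ in $\ell^2(\xi)$. Hence
\[
\big\|\sqrt{M_t(x,\cdot)}-\sqrt\xi\big\|^2\le4\ip\xi{(\sqrt{r_x}-1)^2}\le4\ip\xi{u_x^2}.
\]
Squared Hellinger distances are subadditive over products. So the distance to equilibrium is at most $2\sqrt{kD/n}$, and \eqref{upper} gives the upper bound.

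For the lower bound, start with all coins at one vertex $x$. They then form a sample of size $k$ from $\eta_t=\delta_xM_t$. We follow the two cases in the proof of Theorem \ref{cutoff} a). If $t_*$ is regular, take $T=t_*-s$ with $s$ fixed, and use the vertex $x$ and the statistic $X$ of Proposition \ref{regprofile}. Here $\sigma\ge\sqrt\alpha\,e^s$. Evaluating $X$ on the empirical measure of the coins adds an error whose mean square is at most $\alpha n^2k^{-1}\max_yp_T(x,y)=(\alpha+o(1))n/k$. The same bound holds in equilibrium. So the distance tends to one as $n\to\infty$ and then $s\to\infty$.

In the other case, start from $y_0$. By Step 4, the set $S$ contains at least $n^{\eps/2}$ coins at a time after $(1-4\eps)t_*$, with probability at least $1-C/J-o(1)$. In equilibrium it contains $n^{o(1)}$ coins on average.
\end{proof}

\end{document}
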